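\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Balanced metrics on strictly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smoothly bounded strictly pseudoconvex domain carries a complete balanced metric of each sufficiently large weight, and that in dimension at least two these metrics come in families of arbitrarily large dimension. For large weights this settles the existence and uniqueness problem of M. Engli\v s. The linearized equation is controlled by a blow-up argument; its small-scale symbol agrees with the sum of the one-vertex graphs in H. Xu's formula for the Bergman coefficients.
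\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded domain in $\mathbb C^n$ and let $\Phi$ be a strictly plurisubharmonic function of class $C^2$ on $\Omega$. It defines a K\"ahler metric $g_{i\bar j}=\partial_i\partial_{\bar j}\Phi$, with K\"ahler form and volume form
$$\omega=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\Phi,\qquad d\mu=\frac{\omega^n}{n!}.$$
For a real number $m>0$, choose an orthonormal basis $S_1,S_2,\dots$ of the space of holomorphic functions in $L^2(\Omega,e^{-m\Phi}d\mu)$, and put
\begin{equation}
B_m(\Phi)=e^{-m\Phi}\sum_j|S_j|^2.
\end{equation}
The metric is called {\it balanced} of weight $m$ if $B_m(\Phi)$ is a positive constant. The model is the unit ball with $\Phi=-\log(1-|z|^2)$, where for $m>n$ the constant is
\begin{equation}
P(m)=(m-1)(m-2)\cdots(m-n).
\end{equation}

This condition comes from the theory of quantization \cite{CGR}. On compact manifolds the basic existence theorem is the following \cite{Don}.

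\begin{theorem}{\rm\bf(Donaldson)}
Let $(M,L)$ be a compact polarized manifold with discrete automorphism group, and suppose that $c_1(L)$ contains a K\"ahler metric of constant scalar curvature. Then $L^m$ carries a balanced metric for all large $m$, and after rescaling these metrics converge to the given one.
\end{theorem}

Its proof combines the asymptotic expansion of $B_m$, due to Tian, Catlin, Zelditch and Lu \cite{Tia,Cat,Zel,Lu}, with a moment map on a finite-dimensional space. On a domain the Bergman space is infinite-dimensional and the volume is infinite. Engli\v s \cite{Eng2} raised the problem of whether a smoothly bounded strictly pseudoconvex domain carries a balanced metric, and whether such a metric is unique.

The results known to us all concern metrics with many symmetries. Loi and Mossa \cite{LoM} treated homogeneous bounded domains. Radial metrics were studied by Engli\v s \cite{Eng2} and by Greco and Loi \cite{GL} on the disc, and by Bommier-Hato, Engli\v s and Youssfi \cite{BEY} on the Kepler manifold. Explicit potentials on Hartogs domains were examined by Loi and Zedda \cite{LZ} and by Feng and Tu \cite{FT}. See also \cite{CL,LMZ} for the Simanca metric, and \cite{CLM} for recent work on the related question of which K\"ahler--Einstein metrics are projectively induced. We know of no earlier existence theorem for a general strictly pseudoconvex domain.

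From now on $\Omega$ is bounded and strictly pseudoconvex with $C^\infty$ boundary. Let $\Phi_0$ be the potential of its complete K\"ahler--Einstein metric $g_0$, constructed by Cheng and Yau \cite{CY} and normalized by $\det g_0=e^{(n+1)\Phi_0}$. The function $\sigma=e^{-\Phi_0}$ is comparable to the distance to $\partial\Omega$. We write $C^k_\delta$ for the space of real $C^k$ functions with finite norm
$$\|u\|_{k,\delta}=\sup_\Omega\ \sigma^{-\delta}\sum_{a\le k}|\nabla^au|_{g_0},$$
and $C^\infty_\delta=\bigcap_kC^k_\delta$. Our main result is the following theorem.

\begin{theorem}\label{main}
There are constants $\delta,C,m_0>0$, depending only on $\Omega$, with the following properties.
\begin{enumerate}
\item[i)] Let $m\ge m_0$, and let $f\in C^2(\overline\Omega)$ be real with $\|f\|_{C^2(\overline\Omega)}\le m^{-13}$. Then there is a real analytic strictly plurisubharmonic function $\Phi_{m,f}$ on $\Omega$ such that
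$$B_m(\Phi_{m,f})=P(m),\qquad \|\Phi_{m,f}-\Phi_0-f\|_{2,\delta}\le C/m.$$
In particular its metric is balanced and complete. No other solution $\Phi$ satisfies $\|\Phi-\Phi_{m,f}\|_{2,\delta}\le\frac12m^{-7}$.
\item[ii)] There are $u_1,u_2,\ldots\in C^\infty_\delta$ such that, as $m\to\infty$,
$$\Phi_{m,0}\sim\Phi_0+u_1m^{-1}+u_2m^{-2}+\cdots\qquad\text{in }C^2_\delta.$$
\item[iii)] If $n\ge2$ and $m\ge m_0$, the metrics in {\rm i)} contain continuous injective families of every finite dimension. Uncountably many of them are pairwise inequivalent under ${\rm Aut}(\Omega)$.
\end{enumerate}
\end{theorem}

Thus for large weights existence always holds. Uniqueness fails whenever $n\ge2$, even on the ball and with the constant $P(m)$ fixed, and it is restored locally by prescribing the boundary values of $\Phi-\Phi_0$. We do not treat the weights $n<m<m_0$, and we do not prove global uniqueness for given boundary values.

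As in \cite{Don}, we first construct a formal solution and then correct it. In place of the moment map we invert the linearized equation on $C^2_\delta$. We read off the leading terms of its expansion from the closed formula of Xu \cite{Xu}, which writes the coefficients of $\log B_m$ as sums over strongly connected digraphs. The one-vertex graphs of all weights add up to the operator
$$1-(1-\Delta/m)\,e^{\Delta/m},$$
whose symbol vanishes only at the zero frequency. A moment argument shows that this sum is the true linearization at the length scale $m^{-1/2}$. At larger scales the single graph of weight one takes over. The scales are joined by a blow-up argument in the style of Simon \cite{Sim}. On compact manifolds, related linearized operators were studied by Liu and Ma \cite{LiM} and by Fine \cite{Fin}.

\section{Bergman coefficients and graphs}

We put $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, $R_{i\bar j}=-\partial_i\partial_{\bar j}\log\det g$ and $\rho=g^{i\bar j}R_{i\bar j}$. The geodesic distance is denoted by $d$. Constants $C,c$ never depend on $m$, which is always taken large.

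A family of smooth potentials is called {\it bounded} if their metrics are complete, their injectivity radii have a common positive lower bound, and each covariant derivative of the curvature is uniformly bounded. If $\Phi$ runs over a bounded family, so does $r^{-2}\Phi$ for $0<r\le1$. So does $\Phi+t\varphi$, if $t$ is small and $\varphi$ is bounded in every $C^l$.

Let
$$\cK(x,y)=e^{-m(\Phi(x)+\Phi(y))/2}\sum_jS_j(x)\overline{S_j(y)}.$$
This kernel is differentiated with the Chern connection of the weight $e^{-m\Phi}$. We need the following estimates; see \cite[Theorem 1]{MM2} for the first, and \cite{DLM}, \cite[Theorems 4.1.1 and 6.1.1]{MM} for the second.

\begin{theorem}{\rm(Dai--Liu--Ma, Ma--Marinescu)}
Uniformly in a bounded family,
\begin{gather}
|\nabla^l\cK(x,y)|\le C_l\,m^{n+l/2}e^{-c\sqrt m\,d(x,y)},\label{decay}\\
\Big\|\log B_m-n\log m-\sum_{k=1}^Nb_km^{-k}\Big\|_{C^l}\le C_{N,l}\,m^{-N-1},\label{tyz}
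\end{gather}
where the $b_k$ are universal polynomials in the curvature and its covariant derivatives.
\end{theorem}

The constants in these estimates depend only on the bounds for the geometry. Real $m$ is therefore covered by absorbing the factor $m/[m]$ into $\Phi$. Volumes of balls grow at most exponentially, so for each fixed $\kappa$ and large $m$,
\begin{equation}\label{schur}
\int m^ne^{(\kappa-c\sqrt m)d(x,y)}d\mu(y)\le C.
\end{equation}

A digraph $G$, possibly with loops and multiple edges, is {\it stable} if every vertex has at least two incoming and two outgoing edges. Its {\it weight} is the number of edges minus the number of vertices. It represents a curvature invariant as follows. In K\"ahler normal coordinates, each vertex stands for a partial derivative of $\Phi$, with one holomorphic index for each outgoing edge and one antiholomorphic index for each incoming edge. Indices are contracted along the edges.

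The next statement is the logarithm of \cite[Theorem 1.2]{Xu}, which rests on the recursion of Engli\v s \cite{Eng} and Loi \cite{Loi}.

\begin{theorem}{\rm(Xu)}\label{xu}
We have
$$b_k=-\sum_G\frac{\det(A(G)-I)}{|{\rm Aut}(G)|}\,G,$$
where $G$ runs over the strongly connected stable digraphs of weight $k$ and $A(G)$ is the adjacency matrix.
\end{theorem}

\begin{lemma}\label{onevertex}
The linearization $\dot b_k(v)=\frac d{dt}b_k(\Phi+tv)|_{t=0}$ is a differential operator of order $2k+2$, and
$$\dot b_k=-\frac k{(k+1)!}\Delta^{k+1}+\text{lower order terms}.$$
Moreover $b_1=\rho/2$ and $\dot b_1(v)=-\frac12(\Delta^2v+R^{i\bar j}v_{i\bar j})$.
\end{lemma}

\begin{proof}
A vertex with $e$ half-edges contributes $e/2-1\ge1$ to the weight. In arbitrary coordinates the corresponding tensor involves at most $e$ derivatives of $\Phi$. Hence a graph of weight $k$ with two or more vertices involves at most $2k$ derivatives of $\Phi$.

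The remaining graph has one vertex and $k+1$ loops. For it, $\det(A-I)=k$ and $|{\rm Aut}|=(k+1)!$. It equals $-\Delta^{k-1}\rho$ modulo graphs with more vertices, and it equals $-\rho$ when $k=1$. Finally, $\dot\rho=-\Delta^2v-R^{i\bar j}v_{i\bar j}$.
\end{proof}

Summing these leading terms over all weights gives
\begin{equation}\label{sum}
\sum_{k\ge1}\frac k{(k+1)!}X^{k+1}=1-(1-X)e^X.
\end{equation}
The right-hand side is positive for $X<0$.

\section{The Berezin transform and the linearized equation}

In this section $\Phi$ belongs to a bounded family and $B=B_m(\Phi)$. Put
$$Qv(x)=\int|\cK(x,y)|^2v(y)\,d\mu(y),\qquad E=1-\Delta/m.$$
Then $Q1=B$, and $B^{-1}Q$ is the Berezin transform. Define
\begin{equation}
T=B^{-1}QE,\qquad \Lambda=1-T.
\end{equation}
After integration by parts, $T$ is an integral operator with kernel $\tau=B(x)^{-1}E_y|\cK(x,y)|^2$. It acts on continuous functions of at most a fixed exponential growth, and
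\begin{equation}\label{tau}
\Lambda1=0,\qquad |\nabla^l\tau(x,y)|\le C_l\,m^{n+l/2}e^{-c\sqrt m\,d(x,y)}.
\end{equation}
Since $Q$ and $E$ are symmetric and $B\Lambda=B-QE$, every compactly supported smooth $\varphi$ satisfies
\begin{equation}\label{adjoint}
\int(\Lambda v)\,B\,E\varphi\,d\mu=\int v\,\Big(E(B\Lambda\varphi)+\frac1m[\Delta,B]\varphi\Big)d\mu.
\end{equation}

Define $\cN(v)$ by
\begin{equation}\label{defN}
\log B_m(\Phi+v)=\log B-m\Lambda v+\cN(v).
\end{equation}
Adding a constant to $v$ does not change $\cN(v)$. For a fixed $\kappa>0$ we use the localized norms
$$\|v\|_x=\sup_y\ e^{-\kappa d(x,y)}\sum_{a\le2}|\nabla^av(y)|.$$

\begin{lemma}\label{quad}
For each $l$ there is $C$ such that, if $\|v\|_{C^2},\|v'\|_{C^2}\le(Cm)^{-1}$, then
$$\sum_{a\le l}|\nabla^a(\cN(v)-\cN(v'))|(x)\le Cm^{2+l/2}\big(\|v\|_{C^2}+\|v'\|_{C^2}\big)\|v-v'\|_x.$$
\end{lemma}

\begin{proof}
Replacing $\Phi$ by $\Phi+v$ multiplies the measure $e^{-m\Phi}d\mu$ by $1+\eta$, where
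$$\eta=e^{-mv}\,\frac{\det(g_{i\bar j}+v_{i\bar j})}{\det g}-1=-mEv+\cdots.$$
The new reproducing kernel is obtained from the old one by inverting the Toeplitz operator with symbol $1+\eta$. The Neumann series gives
$$e^{mv(x)}B_m(\Phi+v)(x)=B(x)+\sum_{j\ge1}(-1)^j\int\cK(x,y_1)\eta(y_1)\cK(y_1,y_2)\cdots\eta(y_j)\cK(y_j,x).$$

Insert different functions $\eta_1,\dots,\eta_j$ in the $j$-th term and divide by $B$. Measure the result at $x$ in the submultiplicative norm $\sum_{a\le l}m^{-a/2}|\nabla^a\cdot|(x)/a!$. Derivatives fall only on $B^{-1}$ and on the first and last kernels. Bound the last kernel by $Cm^n$ and integrate the others using \eqref{decay} and \eqref{schur}. This gives the bound $C^j\prod_i\sup|\eta_i|$. By the triangle inequality, a factor $e^{\kappa d(x,y_i)}$ can be distributed among the kernels. So any one of the factors $\sup|\eta_i|$ may be replaced by $\sup_ye^{-\kappa d(x,y)}|\eta_i(y)|$.

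Now $\eta$ is an entire function of $mv$ and $v_{i\bar j}$. Taking logarithms, we see that $mv+\log B_m(\Phi+v)-\log B$ is a convergent series of multilinear terms in $v$. The term of degree $j$ has norm at most $(Cm)^j$, with any one argument measured in $\|\cdot\|_x$ and the others in $C^2$. The linear term is $mTv$. Hence $\cN$ is the sum of the terms of degree at least two, and the estimate follows.
\end{proof}

\begin{lemma}\label{expand}
If $\varphi$ runs over a set which is bounded in every $C^l$, then for all $N,l$,
$$\Lambda\varphi=-\sum_{k=1}^Nm^{-k-1}\dot b_k(\varphi)+O(m^{-N-2})\qquad\text{in }C^l.$$
\end{lemma}

\begin{proof}
Take $t=m^{-A}$ with $A$ a large integer. Apply \eqref{tyz} to order $2A$ to $\Phi+t\varphi$ and to $\Phi$, and subtract. By Lemma \ref{quad} and Taylor's formula,
$$-mt\Lambda\varphi=t\sum_{k\le2A}m^{-k}\dot b_k(\varphi)+O(t^2m^{2+l/2})+O(m^{-2A-1}).$$
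Divide by $mt$ and choose $A$ large.
\end{proof}

We can now show that the formal sum \eqref{sum} describes $\Lambda$ at the scale $m^{-1/2}$.

\begin{proposition}\label{symbol}
Let $m\to\infty$, with arbitrary base points and with potentials in a bounded family. In geodesic coordinates for the metric $mg$, the kernel of $T$ converges locally uniformly to the convolution kernel of $(1-\Delta)e^{\Delta}$ on $\mathbb C^n$.
\end{proposition}

\begin{proof}
By \eqref{tau}, the rescaled kernels are equicontinuous and decay exponentially. Let $\tau_\infty(z,w)$ be a subsequential limit, taken with respect to Lebesgue measure. Fix $z$, and let $x'=z/\sqrt m$ in the unscaled coordinates.

Let $p$ be a homogeneous real polynomial of degree $e$, and put $\varphi=\chi\cdot p(\cdot-x')$, where $\chi$ is a fixed cutoff equal to $1$ near the origin. By dominated convergence,
$$m^{e/2}\,T\varphi(x')\longrightarrow\int\tau_\infty(z,w)\,p(w-z)\,dw.$$

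We compute the same limit from Lemmas \ref{expand} and \ref{onevertex}. The terms with $2k+2<e$ vanish at $x'$. Those with $2k+2>e$ are $o(m^{-e/2})$. If $2k+2=e$, only the leading part of $\dot b_k$ contributes. Therefore the limit is
$$p(0)-\sum_{k\ge1}\frac k{(k+1)!}\Delta^{k+1}p(0)=\big((1-\Delta)e^\Delta p\big)(0).$$
Thus $\tau_\infty(z,\cdot)$ has the same moments as the asserted kernel. Both decay exponentially, so their Fourier transforms are real analytic, and the two kernels coincide.
\end{proof}

\begin{remark}
The same limit can be read off from the Gaussian near-diagonal asymptotics of \cite{DLM}. The proof above uses only the diagonal expansion and the decay estimate.
\end{remark}

\section{Approximate solutions}

We recall what is needed about $g_0$ from \cite{CY,LM}. It has bounded geometry, its Ricci tensor is $-(n+1)g_0$, and $\nabla\Phi_0$ is bounded together with all its covariant derivatives. It dominates a multiple of $\sigma^{-1}$ times the Euclidean metric. There is a smooth defining function $\varrho$, positive on $\Omega$, with
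\begin{equation}\label{cy}
\Phi_0+\log\varrho\in C^\infty_{1/2}.
\end{equation}
Near $\partial\Omega$, the metric with potential $-\log\varrho$ defines the same spaces $C^k_\delta$ as $g_0$.

Fix $\delta_0\in(0,\frac12]$ with $\delta_0\sup|\partial\Phi_0|^2\le n/2$, and put $\delta=\delta_0/4$. For $0<\gamma\le\delta_0$ we have
\begin{equation}\label{barrier}
\Delta\sigma^\gamma=\gamma\big(\gamma|\partial\Phi_0|^2-n\big)\sigma^\gamma\le-\frac{n\gamma}2\sigma^\gamma.
\end{equation}
Let $\cL=\Delta(\Delta-n-1)$. By Lemma \ref{onevertex}, $\dot b_1=-\frac12\cL$ at $\Phi_0$.

\begin{lemma}\label{max}
\begin{enumerate}
\item[i)] Let $M$ be a complete K\"ahler manifold of bounded geometry. Let $\varsigma>0$ be smooth, with $|\nabla\log\varsigma|\le C$ and $\Delta\varsigma\le-c\varsigma$. If $v$ is continuous, $|v|\le C\varsigma$ and $\cL v=0$ weakly, then $v=0$.
\item[ii)] On $(\Omega,g_0)$, the operator $\cL$ is bijective on $C^\infty_{\delta_0}$.
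\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(\Delta-\lambda)w=0$, with $\lambda\ge0$ and $|w|\le C\varsigma$. The bounded function $h=w/\varsigma$ satisfies an equation $\Delta h+V(h)=ah$, where $V$ is a bounded vector field and $a\ge c$. The Omori--Yau maximum principle gives $h=0$. In i), elliptic estimates show that $|\Delta v|\le C\varsigma$. We apply this observation first to $w=\Delta v$ and then to $w=v$.

For ii), solve $(\lambda-\Delta)w=h$ with zero boundary values on an exhaustion of $\Omega$. By \eqref{barrier}, a multiple of $\sigma^{\delta_0}$ is a barrier. The limit lies in $C^\infty_{\delta_0}$ by interior estimates. Use this for $\lambda=0$ and $\lambda=n+1$.
\end{proof}

Let $S=\{\varrho_S>0\}$ be the Siegel domain, where $\varrho_S=2\,{\rm Re}\,z_n-|z'|^2$, and put $\Phi_S=-\log\varrho_S$. Then $B_m(\Phi_S)=P(m)$. Write $S_R$ for the geodesic ball of radius $R$ about $o=(0,\frac12)$. In the next two lemmas $\Phi=\Phi_0+w$, where $w$ runs over a bounded subset of $C^\infty_{\delta_0}$ and is small in $C^2$.

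\begin{lemma}\label{scaling}
There is $\theta>0$ with the following property. For each $x$ near $\partial\Omega$ there are a number $t$ comparable to $\sigma(x)$ and a holomorphic embedding $\Psi:S_R\to\Omega$, with $R=\theta\log(1/t)$ and $\Psi(o)=x$, such that $h=\Phi\circ\Psi+\log t-\Phi_S$ satisfies
$$\|h\|_{C^l(S_1)}\le C_l\,t^{\delta_0},\qquad \sup_{S_R}\big(|h|+|\partial\bar\partial h|\big)\le C\,t^{\delta_0/2}.$$
\end{lemma}

\begin{proof}
Center the coordinates at the boundary point nearest to $x$. After a linear change and a substitution $z_n\mapsto z_n+(\text{quadratic in }z')$, both with uniform bounds, we have $x=(0,t/2)$ and
\begin{equation}\label{normal}
\varrho=2\,{\rm Re}\,z_n-|z'|^2+O\big(|z'|^3+|z'||z_n|+|z_n|^2\big).
\end{equation}
Let $\Psi(z',z_n)=(\sqrt t\,z',tz_n)$ in these coordinates.

On $S_R$, both $|z|$ and $1/\varrho_S$ are at most $Ce^{CR}$. The hyperbolic and Euclidean metrics differ there by factors of the same size. By \eqref{normal}, the function $\log\big((\varrho\circ\Psi)/(t\varrho_S)\big)$ and its complex Hessian are $O(\sqrt t\,e^{CR})$ on $S_R$, provided $\theta$ is small. On $S_1$ all its derivatives are $O(\sqrt t)$.

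By \eqref{cy}, the remaining part $\Phi+\log\varrho$ is bounded in $C^\infty_{\delta_0}$, and $\sigma\circ\Psi\le Cte^{CR}$ on $S_R$. Both estimates follow once $\theta$ is small enough.
\end{proof}

\begin{lemma}\label{boundary}
We have $|\log B_m(\Phi)-\log P(m)|\le Cm\,\sigma^{\delta_0/2}$.
\end{lemma}

\begin{proof}
Put $\epsilon=t^{\delta_0/2}$. The left-hand side is bounded by \eqref{tyz}. We may therefore assume that $x$ is near $\partial\Omega$ and that $m\epsilon$ is small. Identify $S_R$ with its image under $\Psi$, and normalize $\Phi$ by adding $\log t$. The two measures $e^{-m\Phi}d\mu$ and $e^{-m\Phi_S}d\mu_S$ then have ratio $1+O(m\epsilon)$ on $S_R$.

Take the reproducing kernel at the center for either one of the two spaces, normalized to have norm one. Multiply it by a cutoff which is $1$ on $S_{R/2}$ and is supported in $S_R$. By \eqref{decay}, the $\bar\partial$ of the product has $L^2$ norm at most $m^Ce^{-c\sqrt mR}$.

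The metric of the other space is complete, and its curvature is bounded. So H\"ormander's estimate gives a correction of the same size which makes the product holomorphic on that space. The correction is holomorphic on $S_{R/2}$. By the mean value inequality, its pointwise norm at the center is again at most $m^Ce^{-c\sqrt mR}$, and this is less than $t$ for large $m$.

The extremal characterization of $B_m$ now shows that each of the two numbers $B_m(\Phi)(x)$ and $P(m)$ is at least $1-Cm\epsilon$ times the other.
\end{proof}

\begin{proposition}\label{approx}
There are $u_1,u_2,\ldots\in C^\infty_{\delta_0}$ such that, for each $N$, the functions
$$\Phi^N=\Phi_0+\sum_{k=1}^Nm^{-k}u_k,\qquad e_N=\log B_m(\Phi^N)-\log P(m)$$
satisfy $\|e_N\|_{C^l}\le C_{N,l}\,m^{-N-2}$ for all $l$, and $\|e_N\|_{2,\delta}\le C_N\,m^{-N/2}$.
\end{proposition}

\begin{proof}
Write $\log P(m)=n\log m+\sum_k\beta_km^{-k}$, so that $\beta_k=b_k(\Phi_S)$. The Einstein equation gives $b_1(\Phi_0)=\beta_1$. Lemma \ref{scaling} gives $b_k(\Phi_0)-\beta_k\in C^\infty_{\delta_0}$ for all $k$.

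Expand $\sum_jm^{-j}(b_j(\Phi^N)-\beta_j)$ in powers of $1/m$. For $k\le N$, the coefficient of $m^{-k-1}$ is $-\frac12\cL u_k$ plus an element of $C^\infty_{\delta_0}$ determined by $u_1,\dots,u_{k-1}$. Lemma \ref{max} determines $u_k$ so that this coefficient vanishes. The potentials $\Phi^N$ form a bounded family for large $m$, so the first estimate follows from \eqref{tyz}.

On unit balls we have the interpolation inequality $\|e\|_{C^2}\le C\|e\|_{C^0}^{1/2}\|e\|_{C^4}^{1/2}$. Together with Lemma \ref{boundary}, it gives the second estimate.
\end{proof}

\section{The inverse of the linearized operator}

Fix $N$, and let $g$, $\Delta$, $B$ and $\Lambda$ refer to $\Phi^N$. In every $C^l$ we have
\begin{equation}\label{close}
g-g_0=O(m^{-1}),\qquad B/P(m)=1+O(m^{-2}).
\end{equation}

\begin{proposition}\label{inverse}
For large $m$, the operator $\Lambda$ is invertible on $C^2_\delta$, and $\|\Lambda^{-1}\|\le Cm^4$.
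\end{proposition}

We will join $\Lambda$ to an operator which is visibly invertible and has the same behavior at large scales. Let $H=e^{\Delta/m}$ be the heat operator, and put
$$\Lambda_0=\tfrac12(1-H)\big(1-e^{-(n+1)/m}H\big),\qquad \Lambda_s=s\Lambda+(1-s)\Lambda_0\quad(0\le s\le1).$$
By the Gaussian bounds for the heat kernel and its derivatives \cite{CLY},
\begin{equation}\label{form}
\Lambda_s=c_s-T_s,\qquad c_s=\tfrac12(1+s),\qquad\Lambda_s1=0,
\end{equation}
where the kernel of $T_s$ satisfies the bounds in \eqref{tau}. In particular
\begin{equation}\label{smoothing}
\|T_su\|_{2,\delta}\le Cm\|u\|_{0,\delta}.
\end{equation}
By \eqref{barrier} and \eqref{close}, $H\sigma^\delta\le e^{-c/m}\sigma^\delta$. Hence $\Lambda_0$ is invertible on $C^0_\delta$ by a Neumann series, and on $C^2_\delta$ by \eqref{smoothing}.

\begin{lemma}\label{weak}
Consider a sequence of values $s$, of points $x$, and of scales $r\in(0,1]$, such that $\tilde m=mr^2\to\infty$ and $r\to r_\infty$. Suppose that $(\Omega,r^{-2}g,x)$ converges smoothly to a pointed manifold $M$. Let $v$ be continuous functions with $|v|\le Ce^{C\tilde d}$, where $\tilde d$ is the rescaled distance from $x$. If $v\to v_\infty$ and $\tilde m^2\Lambda_sv\to0$ locally uniformly, then
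$$\Delta\big(\Delta-(n+1)r_\infty^2\big)v_\infty=0$$
weakly on $M$.
\end{lemma}

\begin{proof}
Replacing $(\Phi^N,m)$ by $(r^{-2}\Phi^N,\tilde m)$ does not change $\Lambda$, $E$ or $H$. All derivatives below refer to the rescaled metric. Put $D=\frac12\Delta(\Delta-(n+1)r_\infty^2)$.

Transplant a test function $\varphi$ from $M$, and set $\varphi'=(B/P(m))E\varphi$. Then $\varphi'=\varphi+O(1/\tilde m)$ in every $C^l$. The rescaled Ricci tensor is $-(n+1)r^2$ times the metric, up to $o(1)$. So Lemmas \ref{expand} and \ref{onevertex} give
$$\tilde m^2\Lambda\varphi\to D\varphi\qquad\text{in }C^2.$$
Taylor's formula for the heat semigroup gives $\tilde m^2\Lambda_0\varphi'\to D\varphi$ uniformly. At distance at least one from the support of $\varphi$, these functions and their first two derivatives are $O(\tilde m^Ce^{-c\sqrt{\tilde m}\,\tilde d})$.

Now use \eqref{adjoint}, divided by $P(m)$, for $\Lambda$, and use symmetry for $\Lambda_0$. By \eqref{close}, the commutator in \eqref{adjoint} contributes $O(\tilde m^2\cdot\tilde m^{-1}m^{-2})=o(1)$. We obtain
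$$0=\lim\ \tilde m^2\int(\Lambda_sv)\,\varphi'=\int_Mv_\infty\,D\varphi.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
We claim that, for large $m$, all $s\in[0,1]$ and all $u\in C^2_\delta$,
\begin{equation}\label{apriori}
\|u\|_{0,\delta}\le m^3\|\Lambda_su\|_{2,\delta}.
\end{equation}
By \eqref{form} and \eqref{smoothing}, this implies $\|u\|_{2,\delta}\le Cm^4\|\Lambda_su\|_{2,\delta}$. The proposition then follows by the method of continuity.

Suppose that \eqref{apriori} fails along a sequence $m\to\infty$. We pass to subsequences freely, and assume that $s$ converges. Normalize $u$ by
$$\|u\|_{0,\delta}+\sup_{0<d(x,y)\le1}\frac{|u(x)-u(y)|}{\sigma(x)^\delta\,d(x,y)^{1/2}}=1.$$
Then $\|\Lambda_su\|_{2,\delta}\le m^{-3}$. Either there are points $x$ with $|u(x)|\ge\frac14\sigma(x)^\delta$, or there are pairs $x,y$ with $r=d(x,y)\le1$ and
$$|u(x)-u(y)|\ge\tfrac14\,r^{1/2}\sigma(x)^\delta.$$

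\smallskip
{\it Case 1: the first alternative holds, or $r$ stays away from zero.}
Let $M$ be a pointed limit of $(\Omega,g,x)$. The functions $(\sigma/\sigma(x))^\delta$ converge to a function $\varsigma$ as in Lemma \ref{max}. The functions $u/\sigma(x)^\delta$ are locally equicontinuous. They converge to a function $v_\infty\ne0$ with $|v_\infty|\le\varsigma$. Lemma \ref{weak}, applied at scale $1$, gives $\cL v_\infty=0$. This contradicts Lemma \ref{max}.

\smallskip
{\it Case 2: $r\to0$.}
Put $\tilde m=mr^2$ and
$$v=\frac{u-u(x)}{r^{1/2}\sigma(x)^\delta}.$$
Then $v(x)=0$ and $|v(y)|\ge\frac14$. The functions $v$ are locally equicontinuous for the metric $r^{-2}g$. Writing $d=d(x,\cdot)$, we have
\begin{equation}\label{growth}
|v|\le C(d/r)^{1/2}e^{Cd},\qquad |\Lambda_sv|+|\nabla\Lambda_sv|\le Cm^{-3}r^{-1/2}e^{Cd}.
\end{equation}

We first show that $\tilde m$ stays away from zero. If $\tilde m\le1$, then \eqref{tau} and \eqref{growth} give $r|\nabla T_sv|\le C\tilde m^{1/4}$ on the ball of radius $r$ about $x$. Since $c_sv=\Lambda_sv+T_sv$, it follows that
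$$\tfrac14\le|v(y)-v(x)|\le C\tilde m^{1/4}+Cm^{-3}.$$
Thus $\tilde m\ge c$. By \eqref{growth}, $\tilde m^2\Lambda_sv=O(m^{-3/4})$ on bounded sets of the rescaled metric.

The rescaled manifolds converge to $\mathbb C^n$, and $v$ converges to a nonconstant function $v_\infty$ with $|v_\infty(z)|\le C|z|^{1/2}$.

If $\tilde m\to\infty$, Lemma \ref{weak} gives $\Delta^2v_\infty=0$.

If $\tilde m$ has a finite limit, we dilate the coordinates so that this limit is $1$. By Proposition \ref{symbol}, the convergence of the rescaled heat kernels and dominated convergence, $v_\infty$ is annihilated by the Fourier multiplier
$$s\big(1-(1+\lambda)e^{-\lambda}\big)+\frac{1-s}2\big(1-e^{-\lambda}\big)^2,\qquad\lambda=|\xi|^2/4.$$
This multiplier is positive for $\xi\ne0$.

In either case the Fourier transform of $v_\infty$ is supported at the origin. So $v_\infty$ is a polynomial, and its growth forces it to be constant. This contradiction proves \eqref{apriori}.
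\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of {\rm i)}]
Take $N=22$, so that $\|e_N\|_{2,\delta}\le Cm^{-11}$. We look for a solution of the form $\Phi^N+f+w$ with $w\in C^2_\delta$. By \eqref{defN}, the equation $B_m(\Phi^N+f+w)=P(m)$ is equivalent to
\begin{equation}\label{fixed}
w=\Theta(w):=\frac1m\Lambda^{-1}\big(e_N-m\Lambda f+\cN(f+w)\big).
\end{equation}

We first estimate the terms involving $f$. The Euclidean coordinate functions have gradient $O(\sigma^{1/2})$ with respect to $g_0$. Since they are holomorphic, their covariant Hessians are also $O(\sigma^{1/2})$. Moreover $\log\sigma$ is Lipschitz. Thus, if $\kappa$ is fixed large enough,
$$\|f-f(x)\|_x\le C\|f\|_{C^2(\overline\Omega)}\,\sigma(x)^{1/2},\qquad \|w\|_x\le C\|w\|_{2,\delta}\,\sigma(x)^\delta.$$
Both $\Lambda$ and $\cN$ vanish on constants. Comparing $f$ with the constant $f(x)$, and using \eqref{tau} and Lemma \ref{quad}, we get
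$$\|\Lambda f\|_{2,\delta}\le Cm\|f\|_{C^2(\overline\Omega)},\qquad\|\cN(f)\|_{2,\delta}\le Cm^3\|f\|^2_{C^2(\overline\Omega)}.$$
By Proposition \ref{inverse},
$$\|\Theta(0)\|_{2,\delta}\le Cm^3\big(m^{-11}+m^{-11}+m^{-23}\big)\le Cm^{-8}.$$

On the ball $\|w\|_{2,\delta}\le m^{-7}$, Lemma \ref{quad} shows that $\Theta$ has Lipschitz constant at most $Cm^3\cdot m^3\cdot m^{-7}=C/m$. For large $m$, therefore, $\Theta$ has a unique fixed point $w$ in this ball, and $\|w\|_{2,\delta}\le Cm^{-8}$. Put $\Phi_{m,f}=\Phi^N+f+w$.

Its complex Hessian differs from $g_0$ by $O(1/m)$, so it defines a complete K\"ahler metric. The equation says that
$$m\,\Phi_{m,f}=\log\sum_j|S_j|^2-\log P(m),$$
so $\Phi_{m,f}$ is real analytic. The uniqueness assertion follows from the uniqueness of the fixed point.
\end{proof}

\begin{proof}[Proof of {\rm ii)}]
Repeat the construction with $f=0$ and any $N\ge22$. For large $m$ it gives a solution within $C_Nm^{3-N/2}$ of $\Phi^N$ in $C^2_\delta$. By the uniqueness in i), this solution is $\Phi_{m,0}$. Since $N$ is arbitrary, the expansion follows.
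\end{proof}

\begin{proof}[Proof of {\rm iii)}]
The estimates above, applied to $f-f'$, show that $\Theta$ depends continuously on $f$. Hence so does its fixed point.

Fix an open set $U\subset\partial\Omega$ which is not dense. Let $V$ be a space of smooth functions on $\overline\Omega$, of any finite dimension, whose elements vanish on $U$ and are determined by their boundary values. We claim that different small $f\in V$ give different metrics.

If $f$ and $f'$ give the same metric, then $h=\Phi_{m,f}-\Phi_{m,f'}$ is pluriharmonic. It is continuous on $\overline\Omega$, with boundary values $f-f'$. Use the coordinates \eqref{normal} at a point of $U$. Since $n\ge2$, the slices $\{z_n=a\}$, with $a$ small and $|{\rm Im}\,a|<{\rm Re}\,a$, cut out small domains with boundary in $U$. These domains fill an open subset of $\Omega$. By the maximum principle $h$ vanishes on this subset, and hence everywhere. Thus $f=f'$.

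Finally, choose $\dim V>\dim{\rm Aut}(\Omega)$, and give the space of metrics the topology of locally uniform convergence. A small closed cube in $V$ embeds in this space. Each orbit of the Lie group ${\rm Aut}(\Omega)$ is a countable union of compact sets of topological dimension at most $\dim{\rm Aut}(\Omega)$. By the countable sum theorem of dimension theory, countably many orbits cannot cover the cube.
\end{proof}

\section{Computation of $u_1$}

Each $u_k$ can be computed from Theorem \ref{xu}; we do this for $k=1$. There are three strongly connected stable graphs of weight two. Their sum is (see \cite{Lu,Xu})
$$b_2=\frac13\Delta\rho+\frac1{24}|R|^2-\frac16|Ric|^2.$$
With the sign convention of \cite{Xu}, the trace-free part of the curvature of $g_0$ is
$$W_{i\bar jk\bar l}=R_{i\bar jk\bar l}+g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j}.$$
We have $|R|^2=|W|^2+2n(n+1)$, and so $b_2(\Phi_0)-\beta_2=\frac1{24}|W|^2$. The first equation in the proof of Proposition \ref{approx} becomes $\cL u_1=\frac1{12}|W|^2$, that is,
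\begin{equation}
u_1=\frac1{12}(-\Delta)^{-1}(n+1-\Delta)^{-1}|W|^2.
\end{equation}
Suppose that $g_0$ does not have constant holomorphic sectional curvature. Then $u_1>0$ by the maximum principle, and $\partial\bar\partial u_1\not\equiv0$. In that case the balanced metric of $\Phi_{m,0}$ differs from the K\"ahler--Einstein metric by a term of order exactly $1/m$.

\begin{thebibliography}{99}

\bibitem{BEY} H. Bommier-Hato, M. Engli\v s and E.-H. Youssfi, {\it Radial balanced metrics on the unit ball of the Kepler manifold}, J. Math. Anal. Appl. {\bf 475} (2019).

\bibitem{CGR} M. Cahen, S. Gutt and J. Rawnsley, {\it Quantization of K\"ahler manifolds I}, J. Geom. Phys. {\bf 7} (1990).

\bibitem{CLM} M. Caib\u ar, A. Loi and R. Mossa, {\it K\"ahler immersions of Calabi's tubes into complex space forms}, arXiv:2612.03954.

\bibitem{CL} F. Cannas Aghedu and A. Loi, {\it The Simanca metric admits a regular quantization}, Ann. Global Anal. Geom. {\bf 56} (2019).

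\bibitem{Cat} D. Catlin, {\it The Bergman kernel and a theorem of Tian}, in: Analysis and geometry in several complex variables, Birkh\"auser, 1999.

\bibitem{CLY} S.-Y. Cheng, P. Li and S.-T. Yau, {\it On the upper estimate of the heat kernel of a complete Riemannian manifold}, Amer. J. Math. {\bf 103} (1981).

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, {\it On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. {\bf 33} (1980).

\bibitem{DLM} X. Dai, K. Liu and X. Ma, {\it On the asymptotic expansion of Bergman kernel}, J. Differential Geom. {\bf 72} (2006).

\bibitem{Don} S. K. Donaldson, {\it Scalar curvature and projective embeddings I}, J. Differential Geom. {\bf 59} (2001).

\bibitem{Eng} M. Engli\v s, {\it The asymptotics of a Laplace integral on a K\"ahler manifold}, J. Reine Angew. Math. {\bf 528} (2000).

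\bibitem{Eng2} M. Engli\v s, {\it Weighted Bergman kernels and balanced metrics}, RIMS K\^oky\^uroku {\bf 1487} (2006).

\bibitem{FT} Z. Feng and Z. Tu, {\it Balanced metrics on some Hartogs type domains over bounded symmetric domains}, Ann. Global Anal. Geom. {\bf 47} (2015).

\bibitem{Fin} J. Fine, {\it Quantization and the Hessian of Mabuchi energy}, Duke Math. J. {\bf 161} (2012).

\bibitem{GL} A. Greco and A. Loi, {\it Radial balanced metrics on the unit disk}, J. Geom. Phys. {\bf 60} (2010).

\bibitem{LM} J. Lee and R. Melrose, {\it Boundary behaviour of the complex Monge--Amp\`ere equation}, Acta Math. {\bf 148} (1982).

\bibitem{LiM} K. Liu and X. Ma, {\it A remark on ``Some numerical results in complex differential geometry''}, Math. Res. Lett. {\bf 14} (2007).

\bibitem{Loi} A. Loi, {\it The Tian--Yau--Zelditch asymptotic expansion for real analytic K\"ahler metrics}, Int. J. Geom. Methods Mod. Phys. {\bf 1} (2004).

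\bibitem{LoM} A. Loi and R. Mossa, {\it Berezin quantization of homogeneous bounded domains}, Geom. Dedicata {\bf 161} (2012).

\bibitem{LMZ} A. Loi, R. Mossa and F. Zuddas, {\it Finite TYCZ expansions and cscK metrics}, arXiv:1903.07679.

\bibitem{LZ} A. Loi and M. Zedda, {\it Balanced metrics on Hartogs domains}, Abh. Math. Semin. Univ. Hambg. {\bf 81} (2011).

\bibitem{Lu} Z. Lu, {\it On the lower order terms of the asymptotic expansion of Tian--Yau--Zelditch}, Amer. J. Math. {\bf 122} (2000).

\bibitem{MM} X. Ma and G. Marinescu, {\it Holomorphic Morse inequalities and Bergman kernels}, Progress in Mathematics 254, Birkh\"auser, 2007.

\bibitem{MM2} X. Ma and G. Marinescu, {\it Exponential estimate for the asymptotics of Bergman kernels}, Math. Ann. {\bf 362} (2015).

\bibitem{Sim} L. Simon, {\it Schauder estimates by scaling}, Calc. Var. Partial Differential Equations {\bf 5} (1997).

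\bibitem{Tia} G. Tian, {\it On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. {\bf 32} (1990).

\bibitem{Xu} H. Xu, {\it A closed formula for the asymptotic expansion of the Bergman kernel}, Comm. Math. Phys. {\bf 314} (2012).

\bibitem{Zel} S. Zelditch, {\it Szeg\H o kernels and a theorem of Tian}, Internat. Math. Res. Notices (1998).

\end{thebibliography}

\end{document}
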